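\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\I}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
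\end{center}

\centerline{\Large\bf Quasi-stationary distribution for}
\smallskip
\centerline{\Large\bf unstable $P(\Phi)_2$ models}
\bigskip

{\narrower

\noindent\textit{Abstract:} We consider the stochastic quantization equation on the
two-dimensional torus for a polynomial potential that is unbounded below, such as
$\Phi^3_2$, or $\Phi^4_2$ with negative coupling. Its Gibbs measure has infinite mass and
its solutions explode. We prove an a priori bound on the event of survival which is
uniform in the initial condition. Together with the strong Feller property,
irreducibility and reversibility, the bound shows that at every coupling strength the
process conditioned on survival converges exponentially fast to a unique quasi-stationary
distribution, and that the Fokker--Planck Hamiltonian has discrete spectrum. The squared
ground state is the measure proposed by Greensite and Halpern (Nucl.\ Phys.\ B, 1984) for
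bottomless actions. We prove their prediction that its correlation functions have the
Feynman series of the unstable theory as asymptotic expansions.

\bigskip
\noindent\textit{Key words:} stochastic quantization; explosion; false vacuum;
strong Feller property; quasi-stationary distribution.

\smallskip
\noindent\textit{MSC {\rm(2020)} Subject Classification:} 60H17, 60J25, 81T08, 35B44
\par}

\section{Introduction}

\subsection{Background and main result}

The purpose of this paper is to attach a canonical probability measure to every
two-dimensional polynomial field theory whose potential is unbounded below. We obtain it
by running the Langevin dynamics of the theory and conditioning on the event that
explosion has not yet occurred.

Let $(u_t)$ be a Markov process on a space $E$ with lifetime $\zeta$. A probability
measure $\pi$ on $E$ is a \textit{quasi-stationary distribution} (QSD) if
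\[
\PP_\pi(u_t\in\cdot\mid\zeta>t)=\pi,\qquad t\ge0 .
\]
See \cite{CMS} for the general theory. On a non-compact space there may be no QSD, or
infinitely many. Uniqueness is usually derived from a restoring force that brings the
process back from infinity.

Let $\T^2=(\R/\mathbb Z)^2$ and let $\mu$ be the centred Gaussian measure with covariance
$(1-\Delta)^{-1}$. For a real polynomial $P$, the $P(\Phi)_2$ measure is
\[
\nu(\dd x)=\e^{-V(x)}\mu(\dd x),\qquad V(x)=\int_{\T^2}\wick{P(x)},
\]
where the colons denote Wick ordering with respect to $\mu$. Its Langevin dynamics,
proposed by Parisi and Wu \cite{PW}, is the \textit{stochastic quantization equation}
\begin{equation}\label{sqe}
\partial_tu=(\Delta-1)u-\wick{P'(u)}+\sqrt2\,\dot W,
\end{equation}
where $\dot W$ is space-time white noise. Da Prato and Debussche \cite{DPD} solved
\eqref{sqe} locally in time. When $P$ is bounded below, the measure $\nu$ is finite
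\cite{Simon}, solutions are global \cite{MW,TW}, and $\nu$ is reversible \cite{RZZ}.
Tsatsoulis and Weber \cite{TW} proved in this case that solutions come down from infinity,
and deduced exponential ergodicity for quartic $P$.

When $P$ is unbounded below and of degree at least three, $\nu$ has infinite mass. For the
quartic potential with negative coupling, Brydges and Slade \cite{BS} showed that even a
cutoff on the Wick-ordered $L^2$-norm does not make it finite. For the cubic potential such
a cutoff does work, at the price of changing the model; see Oh et al.\ \cite{OST} for both
results. Unstable potentials are nevertheless the basic models of a metastable phase, or
false vacuum \cite{Langer,Coleman}, and every term of their perturbation series is finite.
One would like a measure, defined without auxiliary cutoffs, which this series describes.

Greensite and Halpern \cite{GH} proposed such a measure. For an action $S$, they consider
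the Fokker--Planck Hamiltonian
\begin{equation}\label{FP}
\int\Big[-\frac{\delta^2}{\delta x^2}+\frac14\Big(\frac{\delta S}{\delta x}\Big)^2
-\frac12\frac{\delta^2S}{\delta x^2}\Big].
\end{equation}
Formally this is $\e^{-S/2}H\e^{S/2}$, where $-H$ is the generator of the Langevin
dynamics. If $S$ is bottomless, the zero mode $\e^{-S/2}$ is not square integrable. They
argue that \eqref{FP} still has a normalizable ground state, with positive energy, and that
using its square in place of $\e^{-S}$ preserves the perturbation expansion. See also
\cite{Gr,YN}. These arguments are formal.

We know of no rigorous construction of this ground state for a continuum field theory, and
of no result on QSDs for a stochastic partial differential equation killed at explosion.
The closest works are set in one space dimension, where no renormalization is needed.
There Fern\'andez Bonder and Groisman \cite{FG} proved explosion for heat equations with a
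superlinear source and additive white noise, and Groisman et al.\ \cite{GSS} proved
metastability as the noise tends to zero. Fan and Tough \cite{FT} constructed the QSD of
the stochastic FKPP equation on the circle, whose solutions are bounded and are killed at
fixation. The general criterion of Guillin et al.\ \cite{GNW} asks for a Lyapunov function,
and none is apparent for \eqref{sqe}, since the nonlinearity drives large fields outwards.

We work under the following assumption.

\begin{condition}\label{cond}
The polynomial $P$ has degree $n+1\ge3$ and is unbounded below on $\R$.
\end{condition}

Write $F(z)=-P'(z)=\sum_{k=0}^na_kz^k$. If $n$ is odd, then $a_n>0$. If $n$ is even, we
arrange that $a_n>0$ by replacing $u$ with $-u$.

Let $\CC^s$, with norm $\|\cdot\|_s$, be the closure of $C^\infty(\T^2)$ in the Besov space
$B^s_{\infty,\infty}$. Fix $0<\alpha\le1/(4n)$ and put $E=\CC^{-\alpha}$. Equation
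\eqref{sqe} defines a Markov process on $E$ with continuous paths up to its explosion time
$\zeta$; see Subsection \ref{s:con}. Its killed semigroup is
\[
Q_t\Phi(x)=\EE_x[\Phi(u_t);\,\zeta>t].
\]
We write $Q_t(x,\cdot)$ for the corresponding kernel, and
$\|\varrho\|_\TV=\sup_{|\Phi|\le1}|\varrho(\Phi)|$.

\begin{theorem}\label{main}
Suppose that Condition~\ref{cond} holds.
\begin{itemize}
\item[\rm(i)] The solution to \eqref{sqe} has a unique quasi-stationary distribution $\pi$.
There are constants $\lambda,\gamma,C\in(0,\infty)$ and a bounded continuous function
$h:E\to(0,\infty)$ with $\pi(h)=1$ such that
\begin{equation}\label{conv}
\sup_{x\in E}\big\|\e^{\lambda t}Q_t(x,\cdot)-h(x)\pi\big\|_\TV\le C\e^{-\gamma t},
\qquad t\ge0.
\end{equation}
For every initial distribution $\varrho$ on $E$,
\begin{equation}\label{yaglom}
\big\|\PP_\varrho(u_t\in\cdot\mid\zeta>t)-\pi\big\|_\TV
\le\frac{2C}{\varrho(h)}\,\e^{-\gamma t}.
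\end{equation}
\item[\rm(ii)] On $L^2(\nu)$ we have $Q_t=\e^{-tH}$ for a self-adjoint operator $H$ with
compact resolvent. Its lowest eigenvalue is $\lambda$, which is simple with eigenfunction
$h$. Moreover $\nu(h)<\infty$ and $\pi=h\nu/\nu(h)$.
\item[\rm(iii)] The probability measure $m=h^2\nu/\nu(h^2)$ is the limit in total variation
of $\PP_\varrho(u_s\in\cdot\mid\zeta>s+t)$ as $s,t\to\infty$, for every $\varrho$. It
satisfies $\int\e^{|\ip{x}{\varphi}|}\,m(\dd x)<\infty$ for all $\varphi\in C^\infty(\T^2)$.
\end{itemize}
\end{theorem}

Thus $h\e^{-S/2}$ is the ground state of \eqref{FP}, and $m$ is the Greensite--Halpern
measure. The second theorem compares $m$ with perturbation theory. For $g>0$, let
$\lambda_g,\pi_g,m_g$ be the objects associated with the potential $gP$. We write
$O(g^\infty)$ for a quantity that is $O(g^N)$ for every $N$ as $g\downarrow0$.

\begin{theorem}\label{pert}
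Suppose that Condition~\ref{cond} holds. Then $\lambda_g=O(g^\infty)$ and
$\|\pi_g-m_g\|_\TV=O(g^\infty)$. Let $\Phi$ be a bounded Borel function on $E$, or let
$\Phi(x)=\prod_{i=1}^l\ip{x}{\varphi_i}$ with smooth $\varphi_i$. Then for every $N\ge1$,
\begin{equation}\label{feynman}
m_g(\Phi)=\frac{\sum_{k<N}(-g)^k\mu(\Phi V^k)/k!}{\sum_{k<N}(-g)^k\mu(V^k)/k!}+O(g^N).
\end{equation}
\end{theorem}

\begin{remark}
Theorem \ref{main} requires neither small coupling nor the existence of a potential well.
Both theorems concern a fixed torus. We do not address the infinite volume limit,
reflection positivity, or the sharp asymptotics of $\lambda_g$.
\end{remark}

\subsection{Strategy of the approach}

The proof of Theorem \ref{main} rests on four properties of the killed process.

\medskip
\noindent{\bf (C1) (Uniform tightness)} For all $t,\delta>0$ there is a compact set
$A\subset E$ such that $\sup_{x\in E}Q_t(x,A^c)\le\delta$.

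\smallskip
\noindent{\bf (C2) (Strong Feller property)} For all $t>0$, the map $x\mapsto Q_t(x,\cdot)$
is continuous in total variation.

\smallskip
\noindent{\bf (C3) (Irreducibility)} $Q_t(x,O)>0$ for all $t>0$, $x\in E$ and non-empty open
$O\subset E$.

\smallskip
\noindent{\bf (C4) (Reversibility)} For all $t>0$, the measure
$\PP_\nu((u_s)_{s\le t}\in\cdot\,;\zeta>t)$ on $C([0,t];E)$ is invariant under time
reversal.

\medskip
Condition \ref{cond} is in force from now on. The first of the following propositions is
the main step. It says that a solution either explodes or comes down from infinity.

\begin{proposition}\label{p:tight}
For every $\kappa\in(0,\alpha)$ there is a constant $C$ such that
\[
\sup_{x\in E}\PP_x\big(\zeta>t,\ \|u_t\|_{-\kappa}>R\big)\le Ct^{-1}R^{-1/(48n)},
\qquad 0<t\le1,\ R>0 .
\]
In particular {\bf(C1)} holds.
\end{proposition}

\begin{proposition}\label{p:feller}
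The strong Feller property {\bf(C2)} holds.
\end{proposition}

\begin{proposition}\label{p:irr}
The irreducibility property {\bf(C3)} holds.
\end{proposition}

\begin{proposition}\label{p:rev}
The reversibility property {\bf(C4)} holds, and $\nu(E)=\infty$.
\end{proposition}

\begin{proposition}\label{p:mom}
Let $t,r>0$ and $\varphi\in C^\infty(\T^2)$. Let $0\le h\in L^2(\nu)$ satisfy
$Q_th=\e^{-\lambda t}h$. If
\[
\sup_{x\in E}\PP_x\big(\zeta>t,\ |\ip{u_t}{\varphi}|>r\big)
\le\tfrac1{64}\exp\big(-4\lambda t-8t\|\varphi\|_{L^2}^2\big),
\]
then $\nu(\e^{2|\ip{\cdot}{\varphi}|}h^2)\le2\e^{2r}\nu(h^2)$.
\end{proposition}

Theorem \ref{main} follows from these propositions by a Perron--Frobenius argument of a
familiar type; compare \cite{GNW}.

\begin{proof}[Proof of Theorem~\ref{main}]
\textit{Convergence.} Let $Q=Q_1$ act on the space $B_b(E)$ of bounded Borel functions. For
compact $A$, the operator $\Phi\mapsto\I_AQ_{1/2}\Phi$ is compact, by (C2) and the
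Arzel\`a--Ascoli theorem. By (C1), $Q$ is a norm limit of operators $Q_{1/2}\I_AQ_{1/2}$.
Hence $Q$ is compact.

Choose a compact set $A$ with $Q_{1/2}(0,A)>0$. By (C2) and (C3), the function $Q\I_A$ is
continuous and strictly positive. So $Q\I_A\ge c\I_A$ for some $c>0$, and the spectral
radius of $Q$ equals $\e^{-\lambda}$ with $\lambda\in[0,\infty)$. The Krein--Rutman theorem
states that a non-zero spectral radius of a compact positive operator is an eigenvalue of
the operator and of its adjoint, with positive eigenvectors. Call these $h$ and $\pi$. By
(C2) and (C3), $h$ is continuous and strictly positive. If $A_j\downarrow\emptyset$, then
$Q\I_{A_j}\to0$ pointwise, hence uniformly by compactness, and so $\pi(\I_{A_j})\to0$. Thus
$\pi$ is a measure. It has full support by (C3). Normalize so that $\pi(1)=\pi(h)=1$.

Suppose that $Q\Phi=z\Phi$ with $\Phi\ne0$ complex valued and $|z|=\e^{-\lambda}$. The
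continuous functions $Q|\Phi|\ge|Q\Phi|$ have the same $\pi$-integral, so they coincide.
Since $Q(x,\cdot)$ has full support and $\Phi$ is continuous, $\Phi$ is a constant multiple
of $|\Phi|$. In particular $\pi(\Phi)\ne0$. Therefore the compact operator $Q$ has spectral
radius less than $\e^{-\lambda}$ on the invariant subspace $\ker\pi$. This gives
\eqref{conv} for integer $t$.

As $Q_t$ commutes with $Q$, the function $Q_th$ is a multiple of $h$. The multiple lies in
$(0,1]$ and is multiplicative in $t$, so it equals $\e^{-\lambda t}$. Now \eqref{conv}
follows for all $t$. Applying it to $Q_s\Phi$ gives $\pi Q_s=\e^{-\lambda s}\pi$, so $\pi$
is a QSD. Integrating \eqref{conv} against $\varrho$ and normalizing gives \eqref{yaglom},
and hence uniqueness.

\textit{Identification of $\pi$.} Let $\mathcal D=B_b(E)\cap L^1(\nu)$. By (C4),
$\nu(\Phi Q_t\Psi)=\nu(\Psi Q_t\Phi)$ for $\Phi,\Psi\in\mathcal D$. Multiply by
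$\e^{\lambda t}$ and let $t\to\infty$ to get
\[
\nu(\Phi h)\,\pi(\Psi)=\nu(\Psi h)\,\pi(\Phi).
\]
Since $\nu$ is $\sigma$-finite, we may take $\Psi>0$. So $h\nu$ is a constant multiple of
$\pi$. That is, $\nu(h)<\infty$ and $\pi=h\nu/\nu(h)$. Also $\nu(h^2)=\nu(h)$ and $m=h\pi$.

If $\lambda=0$, then $Q_t1=1$ holds $\pi$-a.e., hence everywhere. Then $h=1$ by
\eqref{conv}, which contradicts $\nu(E)=\infty$. Thus $\lambda>0$.

\textit{The Hamiltonian.} The $Q_t$ are symmetric and sub-Markovian, so they are
self-adjoint contractions of $L^2(\nu)$. On the dense subspace $h\,C_b(E)$ we have
$Q_t\Phi\to\Phi$ as $t\downarrow0$, by dominated convergence. Hence $Q_t=\e^{-tH}$ with $H$
self-adjoint. For real $\Phi\in\mathcal D$,
\[
\e^{\lambda t}\nu(\Phi Q_t\Phi)\to\nu(\Phi h)^2/\nu(h^2),\qquad t\to\infty.
\]
As $\mathcal D$ is dense, the spectral theorem gives $H\ge\lambda$ and
$\ker(H-\lambda)=\R h$. Let $b>0$. Since $Q$ is compact on $B_b(E)$, we have
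$\|Q_k\Phi\|_\infty=O(\e^{-bk})$ for $\Phi$ in a subspace of finite codimension in
$\mathcal D$. For these $\Phi$ we get $\nu(\Phi Q_k\Phi)=O(\e^{-bk})$, so
$\I_{[0,b)}(H)\Phi=0$. Thus $\I_{[0,b)}(H)$ has finite rank, which completes (ii).

Finally, by \eqref{conv}, $\e^{\lambda(s+t)}\varrho Q_s(\Phi\,Q_t1)\to\varrho(h)\pi(\Phi h)$
uniformly in $|\Phi|\le1$. This is the first claim of (iii). The second follows from
Proposition \ref{p:mom} with $t=1$, whose hypothesis holds for large $r$ by (C1).
\end{proof}

The difficulty in Proposition \ref{p:tight} is that no pathwise bound can hold on
$\{\zeta>t\}$, because the solution may explode just after time $t$. We overcome it in two
steps. First, we couple the solution with those obtained by adding the constant forces
$\pm\delta$ to the noise. If both survive until time $t$, the difference between the
coupled solutions controls the original one, and this yields a bound polynomial in
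$1/\delta$ and independent of the initial condition. Second, the constant mode of the noise
is a Gaussian variable, and its values that permit survival form an interval. So the first
step fails to apply with probability only $O(\delta)$. The same argument, run for a long
time, proves Theorem \ref{pert} in Subsection \ref{s:weak}.

Several devices come from earlier work. Our barrier is a relative of the concave
transformation of Brezis et al.\ \cite{BCMR} and of the auxiliary function of Friedman and
McLeod \cite{FM}. The doubling argument is of the type used in \cite{PQS}. Smoothing at a
scale set by the size of the solution is used for stable potentials in \cite{MoW}. The
interpolation behind (C2) is that of Hairer and Mattingly \cite{HM}; as in \cite{HM,LWZ},
the coupling has to be controlled only up to a localizing stopping time. Proposition
\ref{p:mom} is an Agmon-type estimate based on the forward--backward decomposition of Lyons
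and Zheng \cite{LZ}.

\section{Proof}

We first recall how the process is constructed. We then prove Propositions
\ref{p:tight}--\ref{p:mom} and Theorem \ref{pert}. Constants denoted by $C$ may change from
line to line.

\subsection{Construction of the solution}\label{s:con}

Put $S_t=\e^{t(\Delta-1)}$. We use the following standard estimates; see
\cite[Appendix A]{TW}. For $s\le s'<s+2$ and $0<\kappa<\alpha$,
\begin{gather}
\|S_tf\|_{s'}\le C\e^{-t}(t\wedge1)^{-(s'-s)/2}\|f\|_s,\qquad
\|\e^{t\Delta}f-f\|_s\le Ct^{(s'-s)/2}\|f\|_{s'},\label{heat}\\
\|cv\|_{-\kappa}\le C\|c\|_{-\kappa}\|v\|_\alpha,\qquad
\|vw\|_\alpha\le C(\|v\|_\infty\|w\|_\alpha+\|v\|_\alpha\|w\|_\infty).\label{prod}
\end{gather}
When $s<s'$, a norm $\|\cdot\|_0$ in \eqref{heat} may be replaced by the supremum norm
$\|\cdot\|_\infty$.

Consider the deterministic equation
\begin{equation}\label{rem}
\partial_tv=(\Delta-1)v+\sum_{k=0}^dc_kv^k+f,\qquad d\le2n .
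\end{equation}
Its data are $v_0\in E$, coefficients $c_k\in C([0,\infty);\CC^{-\alpha/2})$, and a
measurable force $f$ with $\sup_{t\le T}t^{1/2}\|f_t\|_{-\alpha/2}<\infty$ for every $T$.
Convergence of data refers to these norms on bounded time intervals. Put
\[
|v|_T=\sup_{0<t\le T}(t\wedge1)^\alpha\|v_t\|_\alpha .
\]
The next lemma is the usual local theory \cite{DPD,MW,TW}, which does not use the sign of
the leading coefficient.

\begin{lemma}\label{l:local}
Equation \eqref{rem} has a unique maximal mild solution
$v\in C([0,\zeta);E)\cap C((0,\zeta);\CC^\alpha)$ with $|v|_T<\infty$ for $T<\zeta$. If
$\zeta<\infty$, then $\|v_t\|_{-\alpha}\to\infty$ as $t\uparrow\zeta$. If $T<\zeta$ and a
sequence of data converges to the given data, then the solutions eventually exist on
$[0,T]$ and converge in $C([0,T];E)$ and in $|\cdot|_T$.

Let $v^\theta$ be the solution with constant force $f=\theta\in\R$, and let $\zeta^\theta$ be
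its lifetime. Then $v^\theta$ is non-decreasing in $\theta$, and
$\{\theta:\zeta^\theta>T\}$ is an interval.
\end{lemma}

\begin{proof}
Let $T\le1$. By \eqref{prod} and $d\alpha\le1/2$, on a ball for $|\cdot|_T$ the term
$\sum c_kv^k+f$ has norm and Lipschitz constant $O(t^{-1/2})$ in $\CC^{-\alpha/2}$. Also
$\int_0^t(t-s)^{-3\alpha/4}s^{-1/2}\dd s\le Ct^{1/4}$. By \eqref{heat}, the Duhamel map is
therefore a contraction of a ball for a time $T$ depending only on bounds for the data.
Restarting gives the first group of assertions.

Monotonicity in $\theta$ is classical for smooth data and passes to the limit. A solution
lying between two solutions that exist on $[0,T]$ stays bounded away from time $0$, so it
cannot explode by time $T$.
\end{proof}

Let $W$ be a two-sided cylindrical Wiener process on $L^2(\T^2)$ with $W_0=0$, and let
\[
Z_t=\sqrt2\int_{-\infty}^tS_{t-s}\,\dd W_s .
\]
Each $Z_t$ has law $\mu$. Let $J_j=\e^{\ell_j\Delta}$ with $\ell_j\downarrow0$, let
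$\sigma_j$ be the pointwise variance of $J_jZ_0$, and let $H_k(\cdot,\sigma)$ be the monic
Hermite polynomials with variance $\sigma$. For $x\in E$ define
$\wick{x^k}=\lim_jH_k(J_jx,\sigma_j)$ if these limits exist in $E$ for all $k$, and
$\wick{x^k}=0$ otherwise. Extend the notation linearly to polynomials.

The following is standard; see \cite{DPD,MW} and \cite[Section 2]{TW}. If $\ell_j$ decreases
fast enough, then almost surely $H_k(J_jZ,\sigma_j)\to\wick{Z^k}$ in
$C([0,T];\CC^{-\kappa})$ for all $k$ and all $T,\kappa>0$, and the norms of the limits have
all moments. By stationarity,
\begin{equation}\label{K}
\KK_{\kappa,T}:=\max_{0\le k\le n+1}\sup_{0\le t\le T}\|\wick{Z_t^k}\|_{-\kappa}
\quad\text{satisfies}\quad \EE\KK_{\kappa,T}^p\le C_{\kappa,p}(1+T).
\end{equation}
The binomial formula for Hermite polynomials shows that almost surely, for all $t\ge0$, all
$v\in\CC^\alpha$ and all polynomials $R$,
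\begin{equation}\label{binom}
\wick{R(Z_t+v)}=\sum_k\frac1{k!}\,\wick{R^{(k)}(Z_t)}\,v^k .
\end{equation}

For $x\in E$ and any path $W\in C([0,\infty);\CC^{-2})$, solve pathwise
\[
\partial_tu^j=(\Delta-1)u^j+\sum_{k=0}^na_kH_k(u^j,\sigma_j)+\sqrt2J_j\dot W,\qquad u^j_0=x .
\]
Let $\zeta(x,W)$ be the supremum of those $T$ for which $u^j$ converges in $C([0,T];E)$, and
let $u(x,W)$ be the limit. This is the solution to \eqref{sqe}.

Call a force $f$ \textit{admissible} if it vanishes for large $t$ and
$\sup_tt^{1/4}\|f_t\|_\infty<\infty$. Put $W^f_t=W_t+2^{-1/2}\int_0^tf_s\,\dd s$. Apply Lemma
\ref{l:local} to $u^j-J_jZ$. It shows that almost surely, for all $x$ and all admissible $f$
simultaneously,
\begin{equation}\label{shift}
u(x,W^f)=Z+v,\quad\text{where $v$ solves \eqref{rem} with}\quad
c_k=\frac{\wick{F^{(k)}(Z)}}{k!},\quad v_0=x-Z_0,
\end{equation}
and that the two sides have the same lifetime. Here $d=n$ and $c_n=a_n$. The same
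identification after a time shift gives $u_{s+t}=u_t(u_s,W_{s+\cdot}-W_s)$ on
$\{\zeta>s\}$, and hence the Markov property.

If $f$ is adapted and admissible, Girsanov's theorem and localization show that the law of
$W^f$ is absolutely continuous with respect to that of $W$. By Pinsker's inequality,
\begin{equation}\label{pinsker}
\int_0^\infty\|f_t\|_\infty^2\,\dd t\le a^2\ \text{ a.s.}\quad\Longrightarrow\quad
\|\mathrm{Law}(W^f)-\mathrm{Law}(W)\|_\TV\le a .
\end{equation}

\subsection{Uniform tightness}

The next three lemmas are deterministic. They concern the family $v^\theta$ of Lemma
\ref{l:local} with $d=n$ and $c_n=1$. No constant depends on $v_0$. Put
$\LL=\partial_t-\Delta$ and
\[
\kappa(\eta)=\frac{\alpha\eta}{16n},\qquad 0<\eta\le\frac12 .
\]
We first show that a solution bounded by $M$ nearly solves a classical equation whose
coefficients grow like a small power of $M$.

\begin{lemma}\label{l:smooth}
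For each $\eta\in(0,1/2]$ there are $C$ and $M_0$ with the following property. Let
$M\ge M_0$ and $K\le M$, and suppose that $\|c_k\|_{-\kappa(\eta)}\le K$ for $k<n$ on an
interval $[t_0-M^{-1},t_1]\subset(0,\infty)$. Then there is a polynomial
\[
G(z)=z^n+\sum_{k<n}b_kz^k-z,\qquad |b_k|\le CKM^\eta,
\]
whose coefficients are continuous functions on $[t_0,t_1]\times\T^2$, such that the
following holds. If $|\theta|\le1$ and $\|v^\theta\|_\infty\le M$ on $[t_0-M^{-1},t_1]$,
there are continuous functions $y_-^\theta\le v^\theta\le y_+^\theta$ on
$[t_0,t_1]\times\T^2$, of class $C^{1,2}$ for $t>t_0$, with
\[
|y_\pm^\theta-v^\theta|\le M^{-2},\qquad
|\LL y_\pm^\theta-G(y_\pm^\theta)-\theta|\le M^{-2}.
\]
\end{lemma}

\begin{proof}
Write $v=v^\theta$. By \eqref{prod},
$\|\sum_kc_kv^k+\theta\|_{-\alpha/2}\le CM^n(1+\|v\|_\alpha)$. Fix $t\in[t_0,t_1]$, and put
$\tau=M^{-3n}$ and $N=\sup_{0<s\le\tau}s^{\alpha/2}\|v_{t-\tau+s}\|_\alpha<\infty$.
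Duhamel's formula from time $t-\tau$ and \eqref{heat} give
\[
N\le CM+CM^n\tau^{1/2}(1+N).
\]
For large $M$ this yields $N\le CM$, so $\|v_t\|_\alpha\le CM^{1+3n\alpha/2}\le M^2$. Hence
$\|v_t^k\|_\alpha\le CM^n$ for $k<n$.

Let $\ell=M^{-32n/\alpha}$ and $b_k=\e^{\ell\Delta}c_k$. Since $\kappa(\eta)\le\alpha/4$,
\eqref{heat} gives
\[
\|b_k\|_\infty\le CK\ell^{-\kappa(\eta)/2}=CKM^\eta,\qquad
\|c_k-b_k\|_{-\alpha/2}\le CK\ell^{\alpha/8}\le CM^{1-4n}.
\]
Therefore
\[
r_t=\int_{t_0}^tS_{t-s}\sum_{k<n}(c_k-b_k)(s)\,v_s^k\,\dd s
\]
satisfies $\|r_t\|_\infty\le CM^{1-3n}\le M^{-2n}$. Put $y_\pm^\theta=v-r\pm M^{-2n}$.

The function $v-r$ solves $(\LL+1)(v-r)=v^n+\sum_{k<n}b_kv^k+\theta$. The right-hand side
belongs to $C([t_0,t_1];\CC^\alpha)$, so the solution is classical for $t>t_0$. Thus
$\LL y_\pm^\theta=G(v)+r+\theta$. It remains to note that $|y_\pm^\theta-v|\le2M^{-2n}$ and
that $|G'(z)|\le CM^{n-1+\eta}$ for $|z|\le2M$.
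\end{proof}

Suppose that Lemma \ref{l:smooth} applies to $v^0$ and to $v^\rho$, where
$4M^{-2}\le\rho\le1$. We shall use the notation
\begin{equation}\label{yD}
y=y^0_-,\qquad D=y^\rho_+-y^0_-,\qquad U=\min_{y\le z\le y+D}G'(z).
\end{equation}
Since $v^0\le v^\rho$, we have
\begin{equation}\label{D}
0\le D\le3M,\qquad \LL D\ge UD+\rho/2 .
\end{equation}
A concave power of the difference $D$ will serve as a barrier for $y$.

\begin{lemma}\label{l:contact}
Let $t_0\le s<t_1$.
\begin{itemize}
\item[\rm(i)] If $\Lambda>0$ and $U\ge-\Lambda$ on $[s,t_1]$, then $D\ge\rho/(4\Lambda)$ on
$[s+\Lambda^{-1},t_1]$.
\item[\rm(ii)] Let $a\ge0$ and let $B$ be a positive $C^1$ function on $(s,t_1]$. Suppose
that $D>0$ on $(s,t_1]$ and that $y<a+BD^{2/3}$ at all times close to $s$. Then either this
inequality holds on $(s,t_1]$, or there is a point at which $y=a+BD^{2/3}$ and
\begin{equation}\label{contact}
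G(y)+M^{-2}\ge\Big(\frac{B'}B+\frac23U\Big)(y-a).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{D} and the maximum principle, $D\ge\frac\rho{2\Lambda}(1-\e^{-\Lambda(t-s)})$.
This gives (i). By concavity,
$\LL(D^{2/3})\ge\frac23D^{-1/3}\LL D\ge\frac23UD^{2/3}$. At a point of first contact we have
$\LL y\ge\LL(BD^{2/3})$, and \eqref{contact} follows.
\end{proof}

For large $y$, the left side of \eqref{contact} is about $y^n$, while the term containing $U$
is about $\frac{2n}3y^n$. Since $n\ge2$, this prevents contact. Put $\eta_0=1/(48n)$ and
$\kappa_0=\kappa(\eta_0)$.

\begin{lemma}\label{l:apriori}
Let $T>0$ and $0<\delta\le1$, and suppose that $\|c_k\|_{-\kappa_0}\le K$ on $[0,T]$ for
$k<n$. If $\zeta^{-\delta}>T$ and $\zeta^\delta>T$, then
\[
\|v^0_T\|_\infty\le C\,(K\vee\delta^{-1}\vee T^{-1})^{48n},
\]
where $C$ depends only on $n$ and $\alpha$.
\end{lemma}

\begin{proof}
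\textit{Step 1.} We claim the following for all large $M$, with $\rho=M^{-\eta_0}$. Suppose
that on an interval $[t_1-2\rho,t_1]\subset(0,\infty)$ we have
$\|c_k\|_{-\kappa_0}\le M^{\eta_0}$ for $k<n$, and $\|v^\theta\|_\infty\le M$ for
$\theta\in\{-\rho,0,\rho\}$. Then
\begin{equation}\label{half}
\|v^0_{t_1}\|_\infty\le M/2 .
\end{equation}

Apply Lemma \ref{l:smooth} with $\eta=\eta_0$ and $t_0=t_1-\rho$, and use the notation
\eqref{yD}. Put
\[
L=M^{3\eta_0},\qquad\Lambda=L^n=M^{1/16},\qquad s_1=t_1-\rho/2,\qquad s_2=t_1-\rho/4 .
\]
For large $M$ we have $4/\rho\le L\le\Lambda$. Since $|b_k|\le CM^{2\eta_0}=o(L)$,
\begin{equation}\label{lead}
G(z)=(1+o(1))z^n,\qquad G'(z)=(1+o(1))nz^{n-1}\qquad\text{for }|z|\ge L,
\end{equation}
uniformly as $M\to\infty$.

Suppose first that $n$ is even. Then $\LL y\ge y^2/2$ wherever $y\le-L$. At a first contact
of $y$ with $-L-2/(t-t_0)$ we would have $\LL y\le2/(t-t_0)^2<y^2/2$. So there is no
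contact, and
\begin{equation}\label{below}
v^0\ge y\ge-2L\quad\text{on }[s_1,t_1]\qquad\text{if $n$ is even.}
\end{equation}

Now let $n$ be arbitrary. We have $|G'(z)|\le CL^{n-1}$ for $|z|\le2L$. By \eqref{lead},
$G'(z)>0$ for $z\ge L$, and also for $z\le-L$ if $n$ is odd. Together with \eqref{below},
this gives $U\ge-\Lambda$ on $[s_1,t_1]$. By Lemma \ref{l:contact}(i),
$D\ge\rho/(4\Lambda)\ge\Lambda^{-2}$ on $[s_2,t_1]$.

Apply Lemma \ref{l:contact}(ii) with $s=s_2$, $a=0$ and $B(t)=\Lambda^3/(t-s_2)$. At a
contact point, $y=BD^{2/3}\ge\Lambda/(t-s_2)\ge L$. Hence
$-B'/B\le y/\Lambda\le y^{n-1}/\Lambda$, and \eqref{contact} and \eqref{lead} give
\[
(1+o(1))y^n\ge\Big(\frac{2n}3-o(1)\Big)y^n .
\]
This is impossible. Since $B(t_1)\le\Lambda^4=M^{1/4}$, we conclude that
\[
v^0_{t_1}\le M^{-2}+M^{1/4}(3M)^{2/3}\le M/2 .
\]
For even $n$, the lower bound in \eqref{half} follows from \eqref{below}. For odd $n$, apply
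the upper bound to the family $-v^{-\theta}$. It solves \eqref{rem} with coefficients
$(-1)^{k+1}c_k$, the leading one still being $1$.

\textit{Step 2.} Let $R=C_1(K\vee\delta^{-1}\vee T^{-1})^{1/\eta_0}$, $M_j=2^jR$ and
$\rho_j=M_j^{-\eta_0}$. Choose $C_1$ so large that Step 1 applies to all $M\ge R$, that
$\|c_0+\theta\|_{-\kappa_0}\le R^{\eta_0}$ for $|\theta|\le1$, and that
$\sum_j\rho_j\le\delta\wedge(T/4)$.

Suppose that $\|v_T^0\|_\infty>R$, and put $(\theta_0,\tau_0)=(0,T)$. Assume that
$\|v^{\theta_{j-1}}_{\tau_{j-1}}\|_\infty>M_j/2$. Apply Step 1 with $M=M_j$ and with
$c_0+\theta_{j-1}$ in place of $c_0$. It yields $(\theta_j,\tau_j)$ such that
\[
|\theta_j-\theta_{j-1}|\le\rho_j,\qquad 0\le\tau_{j-1}-\tau_j\le2\rho_j,\qquad
\|v^{\theta_j}_{\tau_j}\|_\infty>M_j .
\]
All these pairs lie in $[-\delta,\delta]\times[T/2,T]$. On this set $\|v^\theta_t\|_\infty$
is bounded, because $v^{-\delta}\le v^\theta\le v^\delta$. This contradicts $M_j\to\infty$.
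\end{proof}

We now return to the random coefficients in \eqref{shift}.

\begin{lemma}\label{l:margin}
For all $x\in E$ and $T,\delta>0$,
\[
\PP\big(\zeta^0>T,\ \zeta^{-\delta}\wedge\zeta^{\delta}\le T\big)\le\delta\sqrt T .
\]
\end{lemma}

\begin{proof}
For a path $W$ put $I(W)=\{\theta:\zeta(x,W^{\theta\I_{[0,T]}})>T\}$. By \eqref{shift}, almost
surely $I(W)=\{\theta:\zeta^\theta>T\}$, which is an interval. Let
\[
\Theta=\sqrt2\,\ip{W_T}{1}/T,\qquad W'_t=W_t-2^{-1/2}\Theta\,(t\wedge T).
\]
Then $\Theta$ is Gaussian with variance $2/T$ and is independent of $W'$. Moreover
$I(W')=I(W)+\Theta$. On the event in question, $\Theta$ belongs to the interval $I(W')$ and
lies within $\delta$ of one of its endpoints. Given $W'$, this has probability at most
$2\delta(T/4\pi)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:tight}]
Multiplying $v^\theta$ by $a_n^{1/(n-1)}$ makes the leading coefficient equal to $1$. It
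changes $\theta$ and the other coefficients by constant factors. Let $0<\delta\le t\le1$. By
Lemma \ref{l:apriori}, on the event
\[
\{\zeta^{-\delta}\wedge\zeta^\delta>t\}\cap\{\KK_{\kappa\wedge\kappa_0,1}\le1/\delta\}
\]
we have $\|u_t\|_{-\kappa}\le\|Z_t\|_{-\kappa}+C\|v^0_t\|_\infty\le C_2\delta^{-48n}$. Lemma
\ref{l:margin} and \eqref{K} now give
\[
\PP_x\big(\zeta>t,\ \|u_t\|_{-\kappa}>C_2\delta^{-48n}\big)\le C\delta/t .
\]
For $\delta>t$ this bound is trivial, so the estimate is proved. Bounded subsets of
$\CC^{-\kappa}$ are relatively compact in $E$. This gives (C1) for $t\le1$, and the Markov
property extends it to all $t$.
\end{proof}

\subsection{Strong Feller property}

Let $x,x'\in E$, and let $v$ be as in \eqref{shift} with $f=0$. Let $\chi:[0,T]\to[0,1]$ be
Lipschitz with $\chi_0=1$ and $\chi_T=0$. Consider
\begin{equation}\label{w}
\partial_tw=(\Delta-1)w+\sum_{k=1}^nc_k\sum_{i=1}^k\binom ki v^{k-i}\chi^{i-1}w^i,
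\qquad w_0=x'-x .
\end{equation}
Multiplying by $\chi$ shows that $v+\chi w$ solves \eqref{rem} with initial value $x'-Z_0$
and force $\chi'w$. At time $T$ it equals $v_T$.

\begin{lemma}\label{l:couple}
Let $\sigma=T\wedge\inf\{t\ge0:\KK_{\alpha/2,t}\ge R\}$. Suppose that on $\{\sigma>0\}$ the
solutions $v$ and $w$ exist on $[0,\sigma]$, with $|w|_\sigma<\infty$ and
$\int_0^\sigma\|\chi'_tw_t\|_\infty^2\,\dd t\le a^2$. Then
\[
\|Q_T(x,\cdot)-Q_T(x',\cdot)\|_\TV\le a+2\,\PP(\KK_{\alpha/2,T}\ge R).
\]
\end{lemma}

\begin{proof}
The force $f=\chi'w\I_{(0,\sigma)}$ is adapted and admissible. By \eqref{shift}, on
$\{\KK_{\alpha/2,T}<R\}$ both $u(x,W)$ and $u(x',W^f)$ survive beyond time $T$, and they agree
at that time. Now use \eqref{pinsker}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:feller}]
Fix $x$, $t$ and $R$, and let $\|x'-x\|_{-\alpha}\le1$. Take $\chi_s=1-s/T$. Each term of the
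double sum in \eqref{w} has degree at most $n$ in $(v,w)$ and contains a factor $w$. So the
contraction argument of Lemma \ref{l:local} applies to $w$ on a ball of radius
$C\|x'-x\|_{-\alpha}$. It gives a deterministic $T\le t\wedge1$, independent of $x'$, such
that $v$ and $w$ exist on $[0,\sigma]$ and $|w|_\sigma\le C\|x'-x\|_{-\alpha}$. By the Markov
property and Lemma \ref{l:couple},
\[
\|Q_t(x,\cdot)-Q_t(x',\cdot)\|_\TV
\le CT^{-1}\|x'-x\|_{-\alpha}+2\,\PP(\KK_{\alpha/2,1}\ge R).
\]
Let $x'\to x$ and then $R\to\infty$.
\end{proof}

\subsection{Irreducibility}

\begin{proof}[Proof of Proposition~\ref{p:irr}]
Fix $x\in E$, $T>0$ and a smooth $\phi\in O$. Since $Z$ is continuous in $E$, we can choose
$s\in(0,T)$ and an index $i$ such that $\PP(\phi+Z_T-J_iZ_s\in O)>0$. Let $\psi$ be a smooth
function of time with $\psi=0$ on $[0,s]$ and $\psi(T)=1$. Put
\[
\bar v_t=S_t(x-Z_0)+\psi(t)\,q,\qquad q=\phi-J_iZ_s-S_T(x-Z_0).
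\]
The function $q$ is smooth, the process $\bar v$ is adapted, and
$Z_T+\bar v_T=\phi+Z_T-J_iZ_s$. On $[0,T]$, $\bar v$ solves \eqref{rem} with the adapted force
\[
f=\Big(\psi'q+\psi\,(1-\Delta)q-\sum_{k=0}^nc_k\bar v^k\Big)\I_{(0,T]} .
\]
Since $n\alpha\le1/4$, we have $\sup_tt^{1/4}\|f_t\|_{-\alpha/4}<\infty$ almost surely. By
\eqref{heat}, the forces $J_jf$ are admissible and converge to $f$ in the sense of Lemma
\ref{l:local}. By that lemma and \eqref{shift}, for some $j$ the event
\[
\{\zeta(x,W^{J_jf})>T,\ u_T(x,W^{J_jf})\in O\}
\]
has positive probability. The law of $W^{J_jf}$ is absolutely continuous with respect to that
of $W$, so $Q_T(x,O)>0$.
\end{proof}

\subsection{Reversibility}

We use the following known result; see \cite{RZZ}, and also \cite{DPD,TW}. If the potential
has even degree and positive leading coefficient, then solutions to \eqref{sqe} are global,
and the corresponding finite measure $\nu$ is reversible for them.

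\begin{proof}[Proof of Proposition~\ref{p:rev}]
Let $q\in\{n+2,n+3\}$ be even, and put $V_q(x)=\int\wick{x^q}$. For $\beta\in(0,1)$ let
$u^\beta$ be the solution for the stable potential $P(z)+\beta z^q$. Start $u^\beta$ and $u$
from $Z_0$, which has law $\mu$ and is independent of $(W_s)_{s\ge0}$. For
$\omega\in C([0,t];E)$ put $\check\omega_s=\omega_{t-s}$ and
\[
N(\omega)=\sup_{s\le t}\|\omega_s\|_{-\alpha}
+\sum_{s\in\{0,t\}}\big(|V(\omega_s)|+|V_q(\omega_s)|\big),\qquad
\chi_R(\omega)=(R-N(\omega))_+\wedge1 .
\]
Note that $\chi_R(\check\omega)=\chi_R(\omega)$. For bounded continuous $\Gamma$, the
reversibility of $u^\beta$ gives
\begin{equation}\label{revb}
\EE\Big[\e^{-V(Z_0)-\beta V_q(Z_0)}\chi_R(u^\beta)
\big(\Gamma(u^\beta)-\Gamma(\check u^\beta)\big)\Big]=0 .
\end{equation}
The integrand is bounded by $2\e^R\|\Gamma\|_\infty$.

Let $\beta\downarrow0$. Lemma \ref{l:local} applies because $q-1\le2n$. On $\{\zeta>t\}$ we
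have $u^\beta\to u$ in $C([0,t];E)$ and $u^\beta_t-Z_t\to u_t-Z_t$ in $\CC^\alpha$. By
\eqref{binom}, $N(u^\beta)\to N(u)$. On $\{\zeta\le t\}$ we have $u^\beta_s\to u_s$ for each
$s<\zeta$, and $\|u_s\|_{-\alpha}\to\infty$ as $s\uparrow\zeta$. So $N(u^\beta)\to\infty$
there. Passing to the limit in \eqref{revb} shows that the finite measure
\[
\chi_R(\omega)\,\PP_\nu(u\in\dd\omega;\zeta>t)
\]
is invariant under time reversal. Letting $R\to\infty$ gives (C4).

The translate of $\mu$ by a constant $a$ has relative entropy $a^2/2$ with respect to $\mu$.
By \eqref{binom}, $V$ has mean $P(a)$ under it. Jensen's inequality gives
$\log\nu(E)\ge-P(a)-a^2/2$, and the right side tends to infinity as $a\to+\infty$.
\end{proof}

\subsection{Exponential moments}

\begin{proof}[Proof of Proposition~\ref{p:mom}]
Write $\EE'$ for integration against $\PP_\nu(\,\cdot\,;\zeta>t)$. For a path $\omega$ put
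\[
\mathsf M(\omega)=\ip{\omega_t-\omega_0}{\varphi}
-\int_0^t\ip{(\Delta-1)\omega_s+\wick{F(\omega_s)}}{\varphi}\,\dd s,
\]
where the integral is set to zero if it does not converge absolutely. By \eqref{binom} and
\eqref{shift}, $\mathsf M(u)=\sqrt2\ip{W_t}{\varphi}$ on $\{\zeta>t\}$. Also
\[
2\ip{u_t-u_0}{\varphi}=\mathsf M(u)-\mathsf M(\check u).
\]
Let $0\le\Phi\in L^2(\nu)$. The Cauchy--Schwarz inequality and (C4) give
\begin{align}
\EE'\big[\Phi(u_0)\Phi(u_t)\e^{\pm2\ip{u_t-u_0}{\varphi}}\big]
&\le\EE'\big[\Phi(u_0)^2\e^{2\mathsf M(u)}\big]^{1/2}\,
\EE'\big[\Phi(u_0)^2\e^{-2\mathsf M(u)}\big]^{1/2}\notag\\
&\le\e^{4t\|\varphi\|_{L^2}^2}\,\nu(\Phi^2).\label{dav}
\end{align}
Let $A=\{|\ip{\cdot}{\varphi}|>r\}$ and $p=\sup_xQ_t(x,A)$. In the same way,
\begin{equation}\label{schur}
\EE'\big[\I_A(u_0)\Phi(u_0)\Phi(u_t)\big]
\le\nu(\Phi^2)^{1/2}\,\nu(\Phi^2Q_t\I_A)^{1/2}\le p^{1/2}\nu(\Phi^2).
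\end{equation}

Take $\Phi=\e^\psi h$ with $\psi=|\ip{\cdot}{\varphi}|\wedge N$. Then
$|\psi(u_0)-\psi(u_t)|\le|\ip{u_t-u_0}{\varphi}|$. Using $h=\e^{\lambda t}Q_th$, and then the
Cauchy--Schwarz inequality with \eqref{dav} and \eqref{schur}, we get
\begin{align*}
\nu(\I_A\Phi^2)
&=\e^{\lambda t}\,\EE'\big[\I_A(u_0)\Phi(u_0)\Phi(u_t)\e^{\psi(u_0)-\psi(u_t)}\big]\\
&\le\sqrt2\,p^{1/4}\e^{\lambda t+2t\|\varphi\|_{L^2}^2}\,\nu(\Phi^2)\le\tfrac12\nu(\Phi^2).
\end{align*}
Hence $\nu(\Phi^2)\le2\nu(\I_{A^c}\Phi^2)\le2\e^{2r}\nu(h^2)$. Let $N\to\infty$.
\end{proof}

\subsection{Weak coupling}\label{s:weak}

\begin{proof}[Proof of Theorem~\ref{pert}]
In this proof $u,v,Q_t,\lambda,h,\pi,m$ and $\nu=\e^{-gV}\mu$ refer to the potential $gP$,
while $V$, $a_n$ and $c_k$ still refer to $P$. Put
\[
\eps=(ga_n)^{1/(n-1)},\quad T=1/\eps,\quad
\BB=\{x:\|x\|_{-\alpha}\le\eps^{-2/3}\},\quad \BB'=\BB\cap\{|gV|\le1\}.
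\]
We take $\eps$ small. The symbols $O(\eps^\infty)$ and $O(g^\infty)$ have the same meaning.

The function $\tilde v=\eps v$ solves \eqref{rem} with coefficients
$\tilde c_k=\eps^{n-k}c_k/a_n$. In particular $\tilde c_n=1$. For each fixed $\kappa$, the
event $\Omega_\kappa=\{\KK_{\kappa,T}<\eps^{-1/10}\}$ has probability $1-O(\eps^\infty)$, by
\eqref{K}. On this event
\begin{equation}\label{small}
\|\tilde c_k\|_{-\kappa}\le C\eps^{n-k-1/10}\quad\text{on }[0,T],\qquad k<n .
\end{equation}

\textit{Step 1: surviving solutions enter $\BB$.} We show that
\begin{equation}\label{enter}
\sup_{x\in E}Q_T(x,\BB^c)=O(\eps^\infty).
\end{equation}
Fix $N\ge1$, and put $\rho=\eps^{N+2}$ and $M=\rho^{-49n}$. Choose $\eta\le\eta_0$, depending
only on $N$ and $n$, such that $M^\eta\le\eps^{-1/10}$. Let $\tilde v^\theta$ solve the
rescaled equation with force $\theta$, which corresponds to the force $\theta/\eps$ for $v$.
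By Lemma \ref{l:margin}, outside an event of probability at most $\eps^N$, the inequality
$\zeta>T$ implies that $\tilde v^{\pm2\rho}$ exist on $[0,T]$. Assume that they do, and that
$\Omega_{\kappa(\eta)}$ occurs.

Lemma \ref{l:apriori}, with $\delta=\rho$ and with $\tilde c_0+\theta$ in place of $c_0$,
gives $\|\tilde v^\theta\|_\infty\le M$ on $[1,T]$ for $\theta\in\{-\rho,0,\rho\}$. Apply
Lemma \ref{l:smooth} with $[t_0,t_1]=[2,T]$, and use the notation \eqref{yD}. By
\eqref{small}, $|b_k|\le C\eps^{4/5}$. Put $a=\eps^{1/2}$. Uniformly in $|z|\ge a$, as
$\eps\to0$,
\begin{equation}\label{pure}
G(z)\pm M^{-2}=z^n-z+o(|z|+|z|^n),\qquad G'(z)=nz^{n-1}-1+o(1+|z|^{n-1}).
\end{equation}

The crude bound $U\ge-M^n$ and Lemma \ref{l:contact}(i) give $D\ge M^{-n-1}$ on $[3,T]$. So
Lemma \ref{l:contact}(ii) applies with $s=3$ and $B(t)=M^{n+2}\e^{-(t-3)/5}$. At a contact
point we have $y\ge a$ and $ay^{n-1}\le a(y+y^n)$. Hence \eqref{contact} and \eqref{pure} give
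\[
y^n-y\ge\frac{2n}3\,y^n-\frac{13}{15}\,y-o(y+y^n),
\]
which is impossible. Since $M$ is a fixed power of $1/\eps$ and $T=1/\eps$, it follows that
\[
\tilde v^0_T\le M^{-2}+a+B(T)(3M)^{2/3}\le2a .
\]
If $n$ is odd, the same argument for $-\tilde v^{-\theta}$ gives $\tilde v_T^0\ge-2a$. If $n$
is even, \eqref{pure} gives $\LL y\ge|y|/2$ wherever $y\le-a$. So $y$ cannot touch the barrier
$-a-2M\e^{-(t-2)/3}$, and again $\tilde v^0_T\ge-2a$.

Thus $\|v_T\|_\infty\le2\eps^{-1/2}$ and $u_T\in\BB$. As $N$ is arbitrary, \eqref{enter}
follows.

\textit{Step 2: solutions started in $\BB$ survive and mix.} Let $x,x'\in\BB$. We use Lemma
\ref{l:couple} with $R=\eps^{-1/10}$ and $\chi_t=(T-t)\wedge1$. On $\{\sigma>0\}$ the initial
values of $\tilde v$ and $\tilde w=\eps w$ have norm $O(\eps^{1/3})$ in $E$, and the bounds
\eqref{small} with $\kappa=\alpha/2$ hold on $[0,\sigma]$. Note that
\[
\sup_{t>0}\int_0^t\e^{-(t-s)/2}\big((t-s)\wedge1\big)^{-3\alpha/4}(s\wedge1)^{-1/4}\,\dd s
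<\infty .
\]
Since $n\ge2$, \eqref{heat} and \eqref{prod} show that the Duhamel map for $\tilde v$ preserves
a ball of radius $C\eps^{1/3}$ for $|\cdot|_\sigma$ and has Lipschitz constant $O(\eps^{1/3})$
there. The same holds for $\tilde w$ in the norm
$\sup_{t\le\sigma}\e^{t/2}(t\wedge1)^\alpha\|\tilde w_t\|_\alpha$. Indeed, after rescaling,
each term of the double sum in \eqref{w} contains a factor $\tilde w$ and a further factor
$\tilde v$, $\tilde w$, or $\tilde c_k$ with $k<n$.

So both solutions exist on $[0,\sigma]$, and $\|\chi'w\|_\infty\le C\eps^{-1}\e^{-T/2}$ there,
since $\chi'$ vanishes outside $[T-1,T]$. Lemma \ref{l:couple} yields
\begin{equation}\label{mix}
\sup_{x,x'\in\BB}\|Q_T(x,\cdot)-Q_T(x',\cdot)\|_\TV=O(\eps^\infty).
\end{equation}

Now start from $u_0=Z_0$, so that $v_0=0$. On $\Omega_{\alpha/2}$ the same contraction gives
$|\tilde v|_T\le C\eps^{n-1/10}$, and hence $\|v_T\|_\alpha\le1$. By \eqref{binom},
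$|gV(u_T)|\le Cg\eps^{-1/10}\le1$, and so $u_T\in\BB'$. Thus
$\mu Q_T(\BB')=1-O(\eps^\infty)$. Also $\mu(\BB')=1-O(\eps^\infty)$, because
$\|x\|_{-\alpha}$ and $V$ have all moments under $\mu$. With \eqref{mix} this gives
\begin{equation}\label{stay}
\inf_{x\in\BB}Q_T(x,\BB')=1-O(\eps^\infty).
\end{equation}

\textit{Step 3: the eigenvalue and the eigenfunction.} By \eqref{stay} and \eqref{enter},
\[
\e^{-\lambda T}\pi(\BB')\ge(1-O(\eps^\infty))\,\pi(\BB),\qquad
\e^{-\lambda T}\pi(\BB^c)=O(\eps^\infty).
\]
Since $\BB'\subset\BB$ and $\pi(\BB)>0$, we get $\lambda T=O(\eps^\infty)$ and
$\pi(\BB')=1-O(\eps^\infty)$.

Next use $h=\e^{\lambda T}Q_Th$. By \eqref{enter},
$\sup_\BB h\ge(1-O(\eps^\infty))\|h\|_\infty$. By \eqref{mix}, the oscillation of $h$ on $\BB$
is $O(\eps^\infty)\|h\|_\infty$. As $\pi(h)=1$, it follows that
$\|h\|_\infty=1+O(\eps^\infty)$ and that $h=1+O(\eps^\infty)$ uniformly on $\BB$. Recall that
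$\pi=h\nu/\nu(h)$ and $m=h\pi$. We obtain
\begin{equation}\label{close}
\|\pi-m\|_\TV+\|m-\nu(\,\cdot\mid\BB')\|_\TV=O(\eps^\infty).
\end{equation}

\textit{Step 4: the expansion.} Fix a smooth $\varphi$. For small $\eps$ we have
$|\ip{x}{\eps\varphi}|\le1$ on $\BB$. By \eqref{enter} and Step 3, Proposition \ref{p:mom}
applies with $t=T$, $r=1$ and the test function $\eps\varphi$. It gives
$m(\e^{2\eps|\ip{\cdot}{\varphi}|})\le2\e^2$.

So for $\Phi$ as in the theorem, both $m(\Phi^2)$ and $\sup_\BB|\Phi|$ are bounded by a power of
$1/\eps$. By \eqref{close} and the Cauchy--Schwarz inequality,
\[
m(\Phi)=\frac{\mu(\Phi\,\e^{-gV}\I_{\BB'})}{\mu(\e^{-gV}\I_{\BB'})}+O(g^\infty).
\]
On $\BB'$ we have $|\e^{-gV}-\sum_{k<N}(-gV)^k/k!|\le\e\,|gV|^N$. After expanding the numerator
and the denominator, we may remove $\I_{\BB'}$ at a cost $O(g^\infty)$, because $\Phi$ and $V$
have all moments under $\mu$. This proves \eqref{feynman}.
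\end{proof}

\end{document}
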